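# The maximal entropy locus of real Hénon maps is an orthant

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every degree $d\ge2$ and every Jacobian $b\neq0$, we show that the real Hénon maps of entropy $\log d$ (with a given leading sign, modulo affine conjugacy) form an analytic copy of the orthant $[0,\infty)^{d-1}$. The interior consists of the hyperbolic horseshoes. The faces correspond to $d-1$ tangencies, which unfold independently. Previously this was known only for $d=2$, by a computer-assisted proof. Our proof uses no computer.

## 1. Introduction

Let $p$ be a real polynomial of degree $d\ge 2$, let $b\in\mathbb R\setminus\{0\}$, and let
$$f(x,y)=(p(x)-by,\;x).$$
Let $K\subset\mathbb C^2$ be the set of points with bounded two-sided orbit. The topological entropy of $f$ on $K\cap\mathbb R^2$ is at most $\log d$ [FM]. If equality holds, $f$ has *maximal entropy*. We call $f$ a *horseshoe* if $K\cap \mathbb R^2$ is hyperbolic and $f$ is conjugate on it to the full shift on $d$ symbols.

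A unique substitution $x\mapsto\lambda x+\mu$ with $\lambda>0$, applied to both coordinates, brings $p$ to the form $\pm x^d+a_{d-2}x^{d-2}+\dots+a_0$. Fix $d$ and the sign. Let $\mathcal H_b\subset \mathcal M_b\subset\mathbb R^{d-1}$ be the sets of coefficients for which $f$ is a horseshoe, respectively has maximal entropy.

**Previous results.** Horseshoes exist for large parameters [DN, FM, HO]. In every degree, Bedford and Smillie [BS1] proved that a map of maximal entropy is either hyperbolic or has a quadratic tangency.

The sets $\mathcal H_b$ and $\mathcal M_b$ themselves have been determined only for $p=x^2-a$. In that case $\mathcal M_b=\{a\ge a_{\rm tgc}(b)\}$ and $\mathcal H_b=\{a>a_{\rm tgc}(b)\}$, with $a_{\rm tgc}$ analytic. This is due to Bedford and Smillie [BS2] for small $|b|$ (see also [CLR]), and to Arai and Ishii [AI] for all $b$. Arai, Ishii and Takahasi [AIT] added that $a_{\rm tgc}$ increases with $|b|$ and that $9/8<a_{\rm tgc}'(0+)<23/8$. Both [AI] and [AIT] rely on computer assistance.

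For $d\ge3$ it was, to my knowledge, unknown whether $\mathcal M_b$ is connected, whether hyperbolic maps are dense in it, and whether all its hyperbolic maps are horseshoes. We answer these questions.

**Theorem A.** *For every $d\ge2$, either sign, and every $b\ne0$, there is a homeomorphism $\tau=(\tau_1,\dots,\tau_{d-1}):\mathcal M_b\to[0,\infty)^{d-1}$ with the following properties.*

1. *Near each point of $\mathcal M_b$, the map $\tau$ extends to a real-analytic coordinate system on $\mathbb R^{d-1}$, analytic in $b$, in which $\mathcal M_b=\{\tau_1,\dots,\tau_{d-1}\ge0\}$.*
2. *A map in $\mathcal M_b$ is hyperbolic if and only if all $\tau_j>0$, and then it is a horseshoe.*
3. *If exactly $k$ of the $\tau_j$ vanish, there are exactly $k$ orbits of tangency between stable and unstable manifolds of periodic points. The tangencies are quadratic, the periodic points involved have period 1 or 2, and the vanishing $\tau_j$ are the splitting parameters.*

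**Corollary B.** *The set $\mathcal M_b$ is contractible and is the closure of $\mathcal H_b$. The set $\mathcal H_b$ is its interior and is diffeomorphic to $\mathbb R^{d-1}$. Exactly one map in $\mathcal M_b$ has $d-1$ orbits of tangency, and it depends analytically on $b$.*

Thus the top level set of the entropy is connected in every degree. The last statement is a rigidity theorem: for each Jacobian there is a unique Hénon analogue of the Chebyshev polynomial.

For $d=2$ we recover, without a computer, the theorem of [AI] and the monotonicity theorem of [AIT]. We also find the exact slopes at the corner.

**Theorem C.** *For $p=x^2-a$ we have $b\,a_{\rm tgc}'(b)>0$ for all $b\ne0$, and*
$$a_{\rm tgc}'(0\pm)=\pm\tfrac32\sqrt2-\tfrac18 .$$

We treat single Hénon maps only, not their compositions.

**Method.** Section 3 turns the reality of $K$ into lower bounds on the critical values of $p$, uniformly in $d$ and $b$. These bounds let us construct the outermost stable and unstable curves as graphs (§4). As in [BS2, AI], the crossings of these curves decide everything (§5). Transversality then follows from a sign pattern and the Perron–Frobenius theorem (§6). Deducing transversality from a spectral radius bound has one-dimensional precedents; see [LSS].

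## 2. Preliminaries

We use the following published results.

* **(R1)** The map $f^N$ has $d^N$ fixed points in $\mathbb C^2$, counted with multiplicity [FM]. The following are equivalent: $f$ has maximal entropy; $K\subset\mathbb R^2$; all periodic points are real. When these hold, periodic points are dense in $K$ [BLS]. In particular, maximal entropy is a closed condition.
* **(R2)** If $f$ has maximal entropy, all periodic points are saddles, so $f^N$ has $d^N$ distinct fixed points. If moreover $K$ is not hyperbolic, then the stable manifold of some periodic point is tangent to the unstable manifold of some periodic point [BS1, Theorems 1 and 2].
* **(R3)** If $f$ has maximal entropy, the unstable eigenvalue of a fixed point has modulus at least $d$. It has modulus at least $d^2$ if $K$ meets only one branch of the real unstable manifold. For $d=2$ and $b<0$, one fixed point is one-sided in this sense [BS1, §1 and Theorem 3].

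**The recurrence.** Divide $x_{n+1}+bx_{n-1}=p(x_n)$ by $1+|b|$ and rename $p$. Orbits are then the solutions of
$$p(x_n)=\alpha x_{n+1}+\beta x_{n-1},\qquad A=|\alpha|>0,\quad B=|\beta|>0,\quad A+B=1. \tag{1}$$
Put $\kappa=\sqrt{AB}\le\frac12$. Reversing time exchanges $\alpha$ and $\beta$. An affine substitution replaces $p$ by
$$p^{\lambda,\mu}(x)=\big(p(\lambda x+\mu)-(\alpha+\beta)\mu\big)/\lambda .$$

The letters $e,\sigma$ denote signs $\pm1$, and $\eta_e$ is the sign of $p$ at $e\infty$. Call $p$ *normalized* if all its zeros lie in $(-1,1)$ and $p(e)=\eta_e$ for both $e$. If $\zeta_i$ are the zeros, then $|p'(e)|=\sum_i|e-\zeta_i|^{-1}>1$. Hence $|p(\pm r)|>r$ for $r>1$.

Call $p$ *oscillating* if $p-w_0$ has $d$ simple real zeros for some real $w_0$. Its critical points $c_1<\dots<c_{d-1}$ then cut $\mathbb R$ into $d$ closed *laps*. Put $\sigma_j=1$ if $c_j$ is a local maximum and $\sigma_j=-1$ otherwise. Write
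$$c_-=c_1,\quad c_+=c_{d-1},\quad C=[c_-,c_+],\quad W=|C|,\quad \omega(\lambda)=\max_{c\in C}\lambda c .$$
Note that $\omega(\lambda)+\omega(-\lambda)=|\lambda|W$. Let $L_e$ be the unbounded lap with endpoint $c_e$. The *height* of $x\in L_e$ is $\eta_e(p(x)-p(c_e))$. For a compact interval $J$, let $D(J)$ be the closed disc with diameter $J$.

**Lemma 1.**

(a) *If $P$ has only real zeros, then $|P(x)|\ge|P(\operatorname{Re}x)|$, and the minimum of $|P|$ on $|x|=r$ is attained at $r$ or $-r$.*

(b) *Let $p$ be oscillating. The inverse of $p$ on a lap extends continuously to the closed upper half-plane, holomorphically inside. Its values lie in the closed upper or lower half-plane according as the lap is increasing or decreasing. The symmetric statement holds on the lower half-plane. The branch $g_e$ belonging to $L_e$ satisfies $e\operatorname{Re}g_e\ge ec_e$. It also satisfies $g_e(D(J))\subset D(g_e(J))$ for $J\subset p(\operatorname{int}L_e)$.*

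(c) *Let $p$ be oscillating. On $\mathbb C\setminus\{w\in\mathbb R:\sigma_jw\le\sigma_jp(c_j)\}$ there is a branch $\gamma_j$ of $p^{-1}$ with values in the open upper half-plane.*

*Proof.* (a) The first claim holds factor by factor. For the second, $\log|P(re^{i\theta})|$ is a concave function of $\cos\theta$.

(b) The extension exists because all critical values are real, and non-real points have non-real preimages. The inclusion of discs is the Schwarz lemma for slit planes, familiar from Sullivan's Poincaré neighbourhoods.

For the real part, take $e=+$. Let $\zeta_1<\dots<\zeta_d$ be the zeros of $p-w_0$, and put $\Theta(x)=\sum\arg(x-\zeta_i)$ on the upper half-plane. Consider the open half-plane that $g_+$ sends upward. On its image $\Theta\notin\pi\mathbb Z$, so $0<\Theta<\pi$ there. On the other hand, for $y>0$,
$$\Theta(c_++iy)=\pi-\arctan\frac y{\zeta_d-c_+}+\sum_{i<d}\arctan\frac y{c_+-\zeta_i}\ge\pi .$$
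Here we used $\sum_{i<d}(c_+-\zeta_i)^{-1}=(\zeta_d-c_+)^{-1}$ and the subadditivity of $\arctan$. Since $\Theta$ increases as $x$ moves left, the claim follows.

(c) Say $\sigma_j=1$. Lift the ray $(p(c_j),\infty)$, starting from $c_j$ into the upper half-plane. The lift could return to $\mathbb R$ only at a local minimum with value greater than $p(c_j)$, and there is none. Now extend the branch to both open half-planes. ∎

The *outward itinerary* starting with $e$ is
$$e_1=e,\qquad e_{n+1}=\eta_{e_n}\operatorname{sgn}\alpha. \tag{2}$$
In (1), placing $x_{n+1}$ in $L_{e_{n+1}}$ pushes $x_n\in L_{e_n}$ outward. For backward time, use $\beta$ in place of $\alpha$. For normalized oscillating $p$, put
$$h_s=\min_e\big(\omega(\eta_e\alpha)-B-\eta_ep(c_e)\big),\qquad h_u=\min_e\big(\omega(\eta_e\beta)-A-\eta_ep(c_e)\big).$$
These are lower bounds for the heights along forward, respectively backward, outward orbits in $[-1,1]$.

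## 3. A priori bounds

**Proposition 2.** *Suppose (1) has maximal entropy and $A\ge B$. Then $p$ is oscillating and affinely equivalent to a normalized polynomial. For the latter, $h_s,h_u>0$. If $d\ge3$, then moreover:*

* *every bounded lap contains a point where $|p'|>1$;*
* *on $L_\pm$ we have $|p'|>2A$ at heights $\ge h_s$, and $|p'|>2\kappa$ at heights $\ge h_u$.*

### Proof for $d=2$

Write the recurrence as $X_n^2=a+X_{n+1}+bX_{n-1}$ with $|b|\le1$. The fixed points $X_-<\frac{1+b}2<X_+$ satisfy $a=X_\pm(X_\pm-1-b)$. Their characteristic polynomials $\chi_\pm(\lambda)=\lambda^2-2X_\pm\lambda+b$ satisfy $\chi_+(1)<0<\chi_-(1)$. So the unstable eigenvalue is positive at $X_+$ and negative at $X_-$.

If $b>0$, (R3) gives $\chi_-(-2)\le0$, hence $a\ge(1+\frac b4)(2+\frac{5b}4)$. If $b<0$, the one-sided fixed point must be $X_+$, so $\chi_+(4)\le0$ and $a\ge(2+\frac b8)(1-\frac{7b}8)$. In both cases
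$$a>2+|b|. \tag{3}$$
Let $R>0$ solve $R^2=a+(1+|b|)R$. By (3), $a>R$. The coordinate $x=X/R$ normalizes $p$, and $h_s\ge h_u=A(a/R-1)>0$. ∎

### Proof for $d\ge3$

**Step 1: $p$ is oscillating.** If $\alpha+\beta=0$, the zeros of $p$ are the fixed points, and (R2) applies.

Otherwise put $F=p/(\alpha+\beta)$. The zeros of $F(F(x))-x$ correspond to the fixed points of $f^2$, so they are real and distinct. Let $c$ be the mean of the zeros of $F$. Since $d^2-1\ge2d$,
$$F(F(x))-x=\text{const}\cdot(F(x)-c)^d\,\big(1+O(x^{-2d})\big)\qquad(x\to\infty).$$
Take logarithmic derivatives. The power sums of order less than $2d$ of the zeros of $F(F(x))-x$ are $d$ times those of the zeros of $F-c$ (compare [BGH]). Hence $\sum_{F(x)=c}g(x)^2>0$ for every nonzero real polynomial $g$ of degree less than $d$. By Hermite's criterion, $F-c$ has $d$ simple real zeros.

**Step 2: a fixed point principle.** Let $\Delta_0$ be a closed disc centred at $0$ with $p^{-1}(\Delta_0)\subset\Delta_0$, and let $\Omega_0$ be its closed upper half. A *forward system* consists of nonempty compact convex sets $\Omega_n\subset\Delta_0$ and continuous branches
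$$G_n:\alpha\Omega_{n+1}+\beta\Omega_{n-1}\to\Omega_n$$
of $p^{-1}$, for $n\ge1$. A *backward system* is the same for $n\le-1$. Given one of each, we claim that
$$\sigma_jp(c_j)\ge\min\{\sigma_j\operatorname{Re}w:\ w\in\alpha\Omega_1+\beta\Omega_{-1}\}. \tag{4}$$
If not, we may take $G_0=\gamma_j$. By the Schauder–Tychonoff theorem, the map $(x_n)\mapsto(G_n(\alpha x_{n+1}+\beta x_{n-1}))$ has a fixed point in $\prod_{n\in\mathbb Z}\Omega_n$. This is a bounded orbit with $x_0\notin\mathbb R$, contradicting (R1).

**Step 3: half-planes.** Take $\Delta_0$ large, and let $H_\nu=\{\nu\operatorname{Im}x\ge0\}$. Put $\nu_0=+$ and $e=\sigma_j\operatorname{sgn}\alpha$. Let $G_1$ be $g_e$ on $\beta H_+$, and let $H_{\nu_1}$ be the half-plane containing its image.

Define $\nu_{n+1}=\nu_{n-1}\operatorname{sgn}(\alpha\beta)$. Then $\alpha H_{\nu_{n+1}}+\beta H_{\nu_{n-1}}$ is a single half-plane. Since $p$ has laps of both orientations, for each $n\ge2$ some branch $G_n$ maps this half-plane into $H_{\nu_n}$.

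Take $\Omega_n=\Delta_0\cap H_{\nu_n}$, and intersect $\Omega_1$ further with $\{e\operatorname{Re}x\ge ec_e\}$. By Lemma 1(b) this is a forward system. Together with the analogous backward system, (4) gives
$$\sigma_jp(c_j)\ge\omega(\sigma_j\alpha)+\omega(\sigma_j\beta). \tag{5}$$
So $p$ varies by at least $W$ on each bounded lap. Such a lap has length at most $W$, and $p'$ vanishes at its ends. It therefore contains a point where $|p'|>1$.

**Step 4: normalization.** For a compact interval $I\supset C$, let $\Phi(I)$ be the interval with endpoints $g_e\big(\eta_e\max\eta_e(\alpha I+\beta I)\big)$. By (5), $\Phi(I)$ is defined and contains $C$ in its interior. The map $\Phi$ is continuous and monotone, and it maps large symmetric intervals into themselves. So it has a fixed interval, which we move to $[-1,1]$. Now $p(e)=\eta_e$ and $C\subset(-1,1)$. Put
$$\varepsilon_e=|e-c_e|,\qquad \varepsilon=\max_e\varepsilon_e,\qquad\theta=\varepsilon/W .$$
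Then $\omega(\lambda)\ge|\lambda|(1-\varepsilon)$, so $\sigma_jp(c_j)\ge1-\varepsilon$.

Fix $e$ and let $\varphi(t)=\eta_e(p(c_e+et)-p(c_e))$. Let $\ell\le W$ be the length of the bounded lap next to $L_e$, and let $V\ge W$ be the variation of $p$ on it. All critical points are real, so $\varphi'(t)=t(t+\ell)k(t)$ with $k$ positive and nondecreasing on $[-\ell,\infty)$. Integrating over $[-\ell,0]$ gives $k(0)\ge6V/\ell^3$. Also $\varphi\le t\varphi'/2$ for $t\ge0$, because $\varphi'/t$ increases. With $\psi(t)=3t^2+2t^3$, we obtain for $t>0$
$$\varphi(t)\ge V\psi(t/W),\qquad \varphi(t)/t^2\text{ is nondecreasing},\qquad \varphi'^2\ge12\varphi/W. \tag{6}$$

Put $T_e=\varphi(\varepsilon_e)=1-\eta_ep(c_e)$. The bound $\sigma_jp(c_j)\ge1-\varepsilon$ gives
$$W\le2-\varepsilon\le T_e\le V+\varepsilon.$$
On the side where $\varepsilon_e=\varepsilon$, (6) now gives $\psi(\theta)\le1+\theta$. This says $(2\theta+1)(\theta^2+\theta-1)\le0$. Therefore
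$$\theta(1+\theta)\le1,\qquad\theta<5/8. \tag{7}$$
In particular $\varepsilon<W\le2-\varepsilon$, so $\varepsilon<1$. Hence the critical values alternate in sign, and $p$ is normalized. We also have
$$\varepsilon_e/T_e\le\tfrac12,\qquad 2/T_e\le1+\theta. \tag{8}$$
The first holds because $T_e\ge W\max(1,\psi(\varepsilon_e/W))$ and $\psi(t)\ge2t$ for $t\ge\frac12$. The second holds because $2\le T_e+\varepsilon$.

**Step 5: heights.** From (5),
$$h_s\ge W(A-\theta B),\qquad h_u\ge W(B-\theta A).$$
So $12h_s/W>\frac92A>4A^2$. By the last inequality in (6), it remains to prove $h_u>ABW/3$. If $B\ge\frac49$, then $A\le\frac54B$ and $h_u/W>\frac7{32}B>AB/3$, as required.

Let $B<\frac49$, and put $\delta=2BW/(3A)$. Let $J_e$ be the set of points of $L_e\cap[-1,1]$ within distance $\delta$ of $e$. Take $\Delta_0$ to be the unit disc, which is allowed by Lemma 1(a). We claim that $\Omega_n=D(J_{e_n})$ and $G_n=g_{e_n}$ form a forward system for each outward itinerary.

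By Lemma 1(b), it suffices to check this for real $x_{n+1}\in J_{e_{n+1}}$ and $x_{n-1}\in[-1,1]$. Write $e=e_n$. The number $\eta_e(\alpha x_{n+1}+\beta x_{n-1})$ lies in $[1-A\delta-2B,\,1]$, and it exceeds $\eta_ep(c_e)$ by at least $h_s>0$. This settles the case $\delta\ge\varepsilon_e$.

Otherwise put $z=\delta/\varepsilon_e<1$. By (6), $p$ varies by at least $T_ez(2-z)$ on $J_e$. Suppose this were less than $A\delta+2B$. Then (8) would give
$$z(2-A/2-z)<(1+\theta)B .$$
The left side is concave in $z$. It equals $3AB$ at $z=2B$ and $(1+B)/2$ at $z=1$, and both values exceed $\frac{13}8B$. Hence $z<2B$, and so the left side exceeds $3Az/2$. By (7),
$$A\delta\le Az\theta W<\tfrac23\theta(1+\theta)BW\le\tfrac23BW .$$
This contradicts the definition of $\delta$ and proves the claim.

Now apply (4) to this forward system, with $e_1=\sigma_j\operatorname{sgn}\alpha$, and to the backward system of Step 3. We get $\sigma_jp(c_j)\ge A(1-\delta)+\omega(\sigma_j\beta)$. Hence $h_u\ge BW-A\delta=BW/3>ABW/3$. ∎

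## 4. The outermost stable and unstable curves

**Proposition 3.** *Let $p$ be normalized and of maximal entropy. There are a disc $\Delta=\{|x|\le\rho\}$ with $\rho>1$, and functions $s_\pm,u_\pm$ holomorphic near $\Delta$, which map $\Delta$ into its interior and $[-1,1]$ into itself. For real $x$ we have $s_e(x),u_e(x)\in L_e$. With*
$$S^\sigma=\alpha\,s_{\sigma\operatorname{sgn}\alpha},\qquad U^\sigma=\beta\,u_{\sigma\operatorname{sgn}\beta},$$
*the following hold on $\Delta$:*
$$p(s_e(x))=S^{\eta_e}(s_e(x))+\beta x,\qquad p(u_e(x))=\alpha x+U^{\eta_e}(u_e(x)), \tag{9}$$
$$|p'\circ s_e|>\kappa+\max(\kappa,A),\qquad |p'\circ u_e|>\kappa+\max(\kappa,B), \tag{10}$$
$$|(S^\sigma)'|<\kappa,\qquad|(U^\sigma)'|<\kappa. \tag{11}$$
*The functions continue analytically to all nearby $(p,\alpha,\beta)$, normalized or not, and (9)–(11) persist.*

*Proof.* By symmetry we may assume $A\ge B$. Take $\rho$ close to $1$, and let $D_e$ be the disc whose diameter joins $c_e$ to $e\rho$. Fix an outward itinerary and $x_0\in\Delta$. Consider the map
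$$(x_n)_{n\ge1}\mapsto\big(g_{e_n}(\alpha x_{n+1}+\beta x_{n-1})\big)_{n\ge1}\quad\text{on }\prod_nD_{e_n}.$$
We have $h_s>0$ and $|p(\pm\rho)|>\rho$. So Lemma 1(b) shows that the $n$-th coordinate of the image lies in a fixed compact subset of $\operatorname{int}D_{e_n}$. By the Schwarz–Pick lemma, the map is a strict contraction for the supremum of the Poincaré distances.

This persists under small complex changes of $x_0,p,\alpha,\beta$. So the unique fixed point is holomorphic in all of them. Put $s_e(x_0)=x_1$. Uniqueness gives $x_n=s_{e_n}(x_{n-1})$, hence (9). It also gives the statements about real points, and shows that $s_e|_{[-1,1]}$ does not depend on $\rho$. Construct $u_e$ in the same way from $h_u>0$.

Next we prove (10). For $d\ge3$, the points $\operatorname{Re}s_e$ and $\operatorname{Re}u_e$ have heights at least $h_s-B(\rho-1)$ and $h_u-A(\rho-1)$. So (10) follows from Proposition 2 and Lemma 1(a) when $\rho$ is close to $1$.

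For $d=2$, use the coordinate $X$ and take $\rho R<a$. Let $\xi_n=|\operatorname{Re}X_{\pm n}|$ along a forward or backward outward orbit, and recall that $(\operatorname{Re}X)^2\ge\operatorname{Re}X^2$.

* Forward, for $n\ge1$, we have $\xi_n^2\ge\xi_{n+1}+(a-\rho R)$. So $\inf_{n\ge1}\xi_n>1$.
* Backward, for $n\ge 1$, we have $\xi_n^2\ge a-\xi_{n-1}+|b|\xi_{n+1}>|b|\xi_{n+1}$. If $\xi_n\le\sqrt{|b|}$, then $\xi_{n+1}^2\ge a-1>1$, and so $\xi_n^2>|b|$, a contradiction. Hence $\xi_n>\sqrt{|b|}$.

Since $|p'|=2A|X|$ and $\kappa=A\sqrt{|b|}$, this gives (10).

Finally, put $m_n=\alpha s_{e_{n+1}}'(x_n)$ along a forward outward orbit. Differentiating (9) gives
$$m_{n-1}\big(p'(x_n)-m_n\big)=\alpha\beta. \tag{12}$$
Suppose $|m_0|\ge\kappa$. By (10) and induction, $|m_n|\ge\max(\kappa,A)+c$ for all $n\ge1$, with some $c>0$. Then $|dx_n/dx_0|=\prod_{k<n}(|m_k|/A)\to\infty$, contrary to Cauchy's estimate. The same argument works backward. This proves (11). ∎

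## 5. The functions $\tau_j$

In this section $p$ is as in Proposition 3, or close to such a polynomial. Choose points $y_1<\dots<y_d$ in $(-1,1)$, one in each lap. Take $|p'|=2\kappa$ at $y_1$ and $y_d$, and $|p'|>1$ at the others. Put
$$q(x)=\eta_+\prod_i(x-y_i),\qquad Q^\sigma=p-S^\sigma-U^\sigma .$$
By (10), on $[-\rho,\rho]$ we have $s_-,u_-<y_1$ and $s_+,u_+>y_d$. In particular $S^-<S^+$ and $U^-<U^+$.

By Lemma 1(a), on $\partial\Delta$ we have $|p|>\rho>|S^\sigma+U^\sigma|$ and $|p'|>1>|(S^\sigma+U^\sigma)'|$. By Rouché's theorem, $Q^\sigma$ has $d$ zeros and $d-1$ critical points in $\Delta$. By (11), $(Q^\sigma)'$ has the sign of $p'$ at each $y_i$. So the critical points are real and simple, with one in each interval $(y_j,y_{j+1})$.

Let $t_j$ be the critical point of $Q^{\sigma_j}$ in $(y_j,y_{j+1})$, and define
$$\tau_j=\sigma_jQ^{\sigma_j}(t_j)=\max_{[y_j,y_{j+1}]}\sigma_jQ^{\sigma_j}.$$
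This is analytic in $(p,\alpha,\beta)$ and independent of the choices made. Put also $t_0=-\rho$, $t_d=\rho$, $\sigma_0=\eta_-$ and $\sigma_d=\eta_+$.

We consider two finite problems. The *periodic problem* is (1) for $n\in\mathbb Z/N$. The *boundary problem* is (1) for $1\le n\le N$, with $x_0,x_{N+1}\in(y_1,y_d)$ prescribed. Each has $d^N$ complex solutions, counted with multiplicity.

**Lemma 4.**

(a) *If $p$ has maximal entropy, then all $\tau_j\ge0$.*

(b) *Suppose all $\tau_j\ge0$, and let $P=p+rq$ with $r>0$. For each word $(i_n)\in\{1,\dots,d\}^N$, both problems for $P$ have a real solution with $x_n\in(t_{i_n-1},t_{i_n})$ and*
$$S^-(x_n)\le\alpha x_{n+1}\le S^+(x_n),\qquad U^-(x_n)\le\beta x_{n-1}\le U^+(x_n). \tag{13}$$
*Here $S^\pm,U^\pm,t_j$ are those of $p$. By counting, these are all the solutions, and they are simple.*

*Proof.* (a) By (9), each zero of $Q^\sigma$ in $\Delta$ is the term $x_0$ of a bounded orbit, so it is real. By Rolle's theorem, the $d-1$ critical points interlace the $d$ zeros. Hence the local maxima of $Q^\sigma$ are $\ge0$ and its local minima are $\le0$.

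(b) In the $n$-th equation, replace $\alpha x_{n+1}$ by the nearest point of $[S^-(x_n),S^+(x_n)]$. Likewise replace $\beta x_{n-1}$ by the nearest point of $[U^-(x_n),U^+(x_n)]$. We have $\sigma_j(P-S^{\sigma_j}-U^{\sigma_j})(t_j)>0$ for $0\le j\le d$. So the Poincaré–Miranda theorem gives a solution of the modified equations in $\prod_n(t_{i_n-1},t_{i_n})$. It remains to show that the modification changes nothing at this solution.

For two consecutive unknowns $x=x_n$ and $y=x_{n+1}$, put
$$\delta_1=\operatorname{dist}\big(\alpha y,[S^-(x),S^+(x)]\big),\qquad \delta_2=\operatorname{dist}\big(\beta x,[U^-(y),U^+(y)]\big).$$
Suppose $\delta_1>0$. Then for some $e$, the point $y$ lies at distance $\delta_1/A$ beyond $s_e(x)$, in the outward direction. Write $\eta=\eta_e$. The function $\eta(p-S^\eta)$ equals $\eta\beta x$ at $s_e(x)$. By (10) and (11), it increases outward with slope greater than $\kappa$. Also $\eta q(y)>0$. Therefore
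$$\eta(P-S^\eta)(y)>\eta\beta x+\kappa\delta_1/A .$$
The modified equation at $n+1$ gives $\eta(P-S^\eta)(y)\le\eta\beta x+\delta_2$. Hence $\delta_2>\kappa\delta_1/A$.

Symmetrically, $\delta_2>0$ implies $\delta_1>\kappa\delta_2/B$. Since $\kappa^2=AB$, we must have $\delta_1=\delta_2=0$. The prescribed boundary values lie in $(y_1,y_d)$, so they are never modified. ∎

By (R1), if all $\tau_j\ge0$ then $p+rq$ has maximal entropy for every $r\ge0$. Thus
$$p\text{ has maximal entropy}\iff\tau_1,\dots,\tau_{d-1}\ge0. \tag{14}$$
In that case, letting $r\to0$ shows that (13) holds on all periodic orbits of $p$. By density it holds on all bounded orbits.

**Lemma 5.** *Statement 3 of Theorem A holds. Consequently, by (R2), a map of maximal entropy is hyperbolic if and only if all $\tau_j>0$.*

*Proof.* Outward itineraries are eventually periodic with period 1 or 2, and the maps $s_e,u_e$ are contractions of $\Delta$ in the Poincaré metric. So the curve $\alpha x_1=S^\sigma(x_0)$ lies in the stable manifold of a point of period 1 or 2. Likewise the curve $\alpha x_1=p(x_0)-U^\sigma(x_0)$ lies in the unstable manifold of such a point.

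The difference of these two graphs is $Q^\sigma$. If $\tau_j=0$, they have a quadratic tangency at $x_0=t_j$, with splitting parameter $\tau_j$. Call its orbit $O_j$. All its other terms lie outside $[y_1,y_d]$, so the orbits $O_j$ are distinct and not periodic. Conversely, if a bounded orbit has $x_0=t_j$, then (13) forces $\tau_j=0$ and $\alpha x_1=S^{\sigma_j}(t_j)$. So that orbit is $O_j$.

Suppose now that $W^u(P_1)$ and $W^s(P_2)$ are tangent at $z$, where $P_1,P_2$ are periodic and $z$ lies on no $O_j$. Then the orbits of $z,P_1,P_2$ avoid $t_1,\dots,t_{d-1}$.

The complex manifolds $W^s(P_1)$ and $W^u(P_2)$ are entire curves on which every $x_n$ is nonconstant. So for all but countably many $c,c'\in(y_1,y_d)$:

* the line $\{y=c\}$ meets $W^s(P_1)$ transversally at a point $z_1$ whose forward orbit avoids the $t_j$;
* the line $\{x=c'\}$ meets $W^u(P_2)$ transversally at a point $z_2$ whose backward orbit avoids the $t_j$.

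All these orbits converge to periodic ones, so they stay at a positive distance from the $t_j$.

Let $k$ be a large multiple of the periods. By the inclination lemma, $f^k\{y=c\}$ and $f^{-k}\{x=c'\}$ contain discs close to neighbourhoods of $z$ in $W^u(P_1)$ and $W^s(P_2)$. These discs meet at least twice near $z$, counting multiplicity. We obtain two solutions, or a multiple solution, of the boundary problem with $N=2k$. With error tending to $0$ as $k\to\infty$, they follow the forward orbit of $z_1$, then the orbit of $z$, then the backward orbit of $z_2$.

Fix a large $k$, and replace $p$ by $p+rq$ with $r>0$ small. The solutions persist with their total multiplicity, and they have the same word. This contradicts Lemma 4(b). ∎

## 6. Proof of Theorem A

**Step 1: normalized polynomials form a slice.** Suppose $p$ and $p^{\lambda,\mu}$ are both normalized, and put $\ell_e=\lambda-1+e\mu$. Then
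$$\eta_e\big(p(e+e\ell_e)-p(e)\big)=\lambda-1+\eta_e(\alpha+\beta)\mu .$$
The right side is a convex combination of $\ell_+$ and $\ell_-$. Also $|p'|>1$ between $e$ and $e+e\ell_e$. Choosing $e$ with $|\ell_e|$ maximal gives $\ell_\pm=0$. So the normalized representative is unique.

The tangent vectors to the affine class of $p$ are $\phi=(\lambda x+\mu)p'-\lambda p-(\alpha+\beta)\mu$. With $\ell_e=\lambda+e\mu$, we have
$$\eta_e\phi(e)=|p'(e)|\,\ell_e-(\text{a convex combination of }\ell_\pm).$$
If $\eta_e\phi(e)\ge0$ for both $e$, then looking at the smaller $\ell_e$ shows that $\ell_\pm\ge0$. Hence $\lambda\ge0$. Applying this to $\pm\phi$ shows that $(\lambda,\mu)\mapsto(\phi(1),\phi(-1))$ is bijective.

So the normalized polynomials with simple zeros parametrize analytically an open subset of $\mathbb R^{d-1}$. This subset contains $\mathcal M_b$ by Proposition 2. The tangent space of the slice is $\mathcal T=\{v:\deg v\le d,\ v(\pm1)=0\}$. From now on we regard $\mathcal M_b$ as a subset of the slice.

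**Step 2: $\mathcal M_b$ is connected.** Let $Z$ be the set of polynomials $P$ of degree $d$ for which there are $z_0<\dots<z_d$ with $\sigma_jP(z_j)>\max_i|z_i|$ for all $j$. By Lagrange interpolation, $Z$ is a continuous image of a connected set. Every $P\in Z$ has maximal entropy, by the Poincaré–Miranda theorem applied to the periodic problem.

If $p\in\mathcal M_b$, the ray $p+rq$, $r\ge0$, consists of maps of maximal entropy. For large $r$ it lies in $Z$, as the points $t_0,\dots,t_d$ show. So $\mathcal M_b$ is nonempty and connected.

**Step 3: the derivative of $\tau_j$.** Let $x_0=t_j$, $\alpha x_1=S^{\sigma_j}(x_0)$ and $\beta x_{-1}=U^{\sigma_j}(x_0)$, and continue outward in both directions. The quantities $E_n=p(x_n)-\alpha x_{n+1}-\beta x_{n-1}$ vanish for $n\ne0$, and $\tau_j=\sigma_jE_0$. Put
$$w_0=\sigma_j,\qquad w_n=\frac{\alpha\,w_{n-1}}{p'(x_n)-m_n}\quad(n\ge1), \tag{15}$$
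and define $w_{-n}$ symmetrically.

By (10) and (11), the $w_n$ decay geometrically. The sign of $p'$ on $L_e$ is $e\eta_e$. So (2) gives, by induction,
$$\operatorname{sgn}w_n=\eta_e\quad\text{when }n\ne0\text{ and }x_n\in L_e. \tag{16}$$
By (12), $p'(x_n)w_n=\alpha w_{n-1}+\beta w_{n+1}$ for $n\neq0$. This also holds for $n=0$, because $(Q^{\sigma_j})'(t_j)=0$.

Differentiate $\tau_j=\sum w_nE_n$ along a variation $(v,\dot\alpha,\dot\beta)$, keeping the $w_n$ fixed. The derivatives $\dot x_n$ are bounded by Cauchy's estimate, and their contributions cancel. Hence
$$\dot\tau_j=\sum_{n\in\mathbb Z}w_n\big(v(x_n)-\dot\alpha x_{n+1}-\dot\beta x_{n-1}\big). \tag{17}$$
For the rest of this section $\dot\alpha=\dot\beta=0$.

**Step 4: transversality.** Let $p\in\mathcal M_b$. Let $v_1,\dots,v_{d-1}$ be the basis of $\mathcal T$ with $\sigma_jv_k(t_j)=\delta_{jk}$. The zeros of $v_k$ are $\pm1$ and the $t_j$ with $1\le j\le d-1$, $j\ne k$. So $v_k$ has sign $\sigma_{d-1}=-\eta_+$ on $(t_{d-1},1)$, and sign $\sigma_1=-\eta_-$ on $(-1,t_1)$.

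The points $x_n$ with $n\ne0$ lie in $[-1,y_1)\cup(y_d,1]$. By (16) and (17), the matrix of $d\tau|_{\mathcal T}$ in this basis is
$$I-\Gamma,\qquad\text{where all entries of }\Gamma\text{ are nonnegative}.$$
The matrix $\Gamma$ is continuous on $\mathcal M_b$. We show that its spectral radius is always less than $1$.

*The spectral radius never equals $1$.* For $v=q$, every term of (17) is positive. Choose $\phi$ as in Step 1 with $\phi(\pm1)=q(\pm1)$. Then $\lambda\ge0$ and $q-\phi\in\mathcal T$. An affine substitution divides $\tau$ by its scaling factor, so $d\tau(\phi)=-\lambda\tau$. Thus
$$d\tau_j(q-\phi)=d\tau_j(q)+\lambda\tau_j>0\quad\text{for all }j.$$
If the spectral radius were $1$, the Perron–Frobenius theorem would give a nonzero row vector $c\ge0$ with $c(I-\Gamma)=0$. Then $\sum c_j\,d\tau_j$ would vanish on $\mathcal T$, a contradiction.

*The spectral radius is small somewhere.* Let $q_0$ have leading sign $\eta_+$ and $d$ simple real zeros, the extreme ones being $\pm1$. Let $l$ be affine with $l(e)=\eta_e$. For large $r$, the polynomial $p_r=rq_0+l$ is normalized and lies in $Z$.

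As $r\to\infty$, the $t_j$ tend to the critical points of $q_0$, so the $v_k$ stay bounded. The points $x_n$ with $n\ne0$ lie in the outer laps and satisfy $|p_r(x_n)|\le1$. So $|p_r'(x_n)|\to\infty$ uniformly in $n$. By (15), $\Gamma\to0$.

Since $\mathcal M_b$ is connected, the spectral radius is less than $1$ everywhere. So $d\tau|_{\mathcal T}$ is invertible. Together with (14), this proves statement 1. It also shows that $\tau:\mathcal M_b\to[0,\infty)^{d-1}$ is a local homeomorphism.

**Step 5: properness.** We have $\tau_j\ge\sigma_jQ^{\sigma_j}(c_j)\ge|p(c_j)|-1$. So a bound on $\tau$ bounds $p$ on $[-1,1]$. The leading coefficient of a normalized polynomial has modulus at least $2^{-d}$. Hence limits of normalized polynomials have degree $d$ and are normalized. Since maximal entropy is a closed condition, $\tau$ is proper.

A proper local homeomorphism is a covering. The orthant is simply connected and $\mathcal M_b$ is connected, so $\tau$ is a homeomorphism.

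**Step 6: horseshoes.** The set where all $\tau_j>0$ is connected, and $K$ is hyperbolic there by Lemma 5. The set $K$ is the maximal invariant set in a large bidisc. So, by structural stability, the conjugacy class of $f|_K$ is constant on this set.

This set contains the large multiples of a polynomial with $d$ simple real zeros. These are the classical $d$-fold horseshoes [FM, HO]. This proves statement 2. Statement 3 is Lemma 5. ∎

Corollary B follows at once.

## 7. Proof of Theorem C

Consider $x_n^2-a=\alpha x_{n+1}+\beta x_{n-1}$, now without requiring $A+B=1$. By Theorem A and (3), maximal entropy holds exactly for $a\ge a^*(\alpha,\beta)$, with $a^*$ analytic. Rescaling and time reversal show that $a^*$ is symmetric and that $a^*(\lambda\alpha,\lambda\beta)=\lambda^2a^*(\alpha,\beta)$. Also $a_{\rm tgc}(b)=a^*(1,b)$.

At the tangency we have $w_0=-1$ and $w_n>0$ for $n\ne0$. By (17) and Theorem A, up to a positive factor,
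$$\partial_a\tau=1-\sum_{n\ne0}w_n>0,\qquad\partial_\alpha\tau=-\sum_nw_nx_{n+1},\qquad\partial_\beta\tau=-\sum_nw_nx_{n-1}.$$
By the symmetries of $a^*$, monotonicity follows once we show that $\partial_\alpha\tau<0$ and $b\,\partial_\beta\tau<0$ at $(\alpha,\beta)=(1,b)$ for $|b|\le1$.

Sections 4 and 5 give $|x_0|<\sqrt{|b|}$. They also give $|x_n|>1$ and $|x_{-n}|>\sqrt{|b|}$ for $n\ge1$. The signs are $x_1<0<x_n$ and $bx_{-1}<0<bx_{-n}$ for $n\ge2$. By (15) and (11),
$$\frac{w_n}{|w_{n-1}|}<\frac1{2|x_n|-1},\qquad\frac{w_{-n}}{|w_{1-n}|}<\frac{|b|}{2|x_{-n}|-\sqrt{|b|}} .$$
So both $w_{\pm n}$ and $w_{\pm n}|x_{\pm n}|$ are less than $|w_{\pm(n-1)}|$.

By (3) and the recurrence, $x_1^2>3$ and $x_{-1}^2>2+|b|-\sqrt{|b|}\ge\frac74$. Hence
$$|x_{\pm1}|>1.32,\qquad w_1<0.41,\qquad w_{-1}<0.61.$$
The identity $-2x_0=w_{-1}+bw_1$ then gives $|x_0|<0.51$.

Consider $\sum_{n\ge1}w_{\pm n}x_{\pm(n-1)}$. The first term has modulus less than $0.32$, and the second has modulus less than $1$. The remaining terms have the sign opposite to the second, and their total modulus is less than $\sum_{n\ne0}w_n<1$. So the whole sum has modulus less than $1.32$. Therefore
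$$b\,\partial_\beta\tau<|b|\,(1.32-|x_{-1}|)<0,\qquad\partial_\alpha\tau<1.32-|x_1|<0 .$$

Finally let $b\to0\pm$. From
$$R<a=x_0^2+|x_1|+|bx_{-1}|\le|b|+(1+|b|)R$$
we get $a\to2$ and $R\to2$. Then $x_0\to0$, $x_1\to-2$ and $x_{-1}\to\mp\sqrt2$. The number $\xi=\inf_{n\ge2}x_n$ satisfies $\xi^2\ge a+\xi-|b|R$, so $x_n\to2$ uniformly for $n\ge2$.

Hence $w_n\to4^{-n}$ for $n\ge1$, with a uniform geometric bound, while $w_{-n}<|b|^{n/2}$. Therefore
$$\partial_a\tau\to\tfrac23,\qquad\partial_\beta\tau\to\mp\sqrt2+\tfrac18-\tfrac1{24}.$$
So $a'_{\rm tgc}=-\partial_\beta\tau/\partial_a\tau\to\pm\frac32\sqrt2-\frac18$. ∎

The value $-\frac32\sqrt2-\frac18=-2.246320\ldots$ agrees with the numerical slope $s_0^-$ in [AIT, Table 2].
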